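\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Xl}{\mathcal X}
\newcommand{\Zl}{\mathcal Z}
\newcommand{\Vl}{\mathcal V}
\newcommand{\Jl}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\p}{\mathbb P}
\renewcommand{\k}{\mathrm k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\NE}{\overline{NE}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
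\newtheorem{example}[theorem]{Example}

\title[The plane Cremona group acts on a CAT(0) complex of dimension 8]{The plane Cremona group acts on a CAT(0) complex of dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the plane Cremona group acts by semisimple isometries and without fixed point on a complete $\CAT(0)$ polyhedral complex of dimension $8$, glued from nef cones of rational surfaces. Over an algebraically closed field, $8$ is the least dimension of a complete $\CAT(0)$ space with a fixed point free action in which $\Aut(\p^2)$ has bounded orbits.
\end{abstract}

\maketitle

\section{Introduction}

Let $\k$ be a field and let $\Bir_\k(\p^2)$ be the plane Cremona group over $\k$. For some fields this group acts non-trivially on a tree. Zimmermann proved that $\Bir_\R(\p^2)$ is a non-trivial amalgam \cite{Zim}, and Lamy and Zimmermann proved the same over perfect fields with a Galois extension of degree $8$ \cite{LZ}. Over an algebraically closed field the situation is more rigid. By the Noether--Castelnuovo theorem the group is generated by $\Aut_\k(\p^2)$ and the involution
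\[\sigma\colon[x:y:z]\mapsto[yz:xz:xy],\]
and Cornulier showed that it is not a non-trivial amalgam \cite[Appendix]{CL}.

Two kinds of spaces have been used in place of a tree. The hyperbolic space in the Picard--Manin space \cite{Can} and the cube complexes of Lonjou and Urech \cite{LU} are non-positively curved, but have infinite dimension. The complex of Wright \cite{Wri} and the square complex of Sarkisov links \cite{LZ} have dimension $2$ and are simply connected, but come with no curvature bound; see \cite{Lon} for the coarse geometry of the first and \cite{He} for higher cells extending the second. To our knowledge it was open whether $\Bir_\C(\p^2)$ acts on any finite-dimensional $\CAT(0)$ space without fixing a point of the space or of its boundary. We construct such an action and show that its dimension is optimal.

Suppose that $\k$ is algebraically closed. For a smooth projective surface $Y$ with a birational map to $\p^2$ and with $K_Y^2\geq1$, that is, of Picard rank at most $9$, put
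\[P_Y=\{x\in N^1(Y)_\R\mid x\text{ is nef and }-K_Y\cdot x=1\}.\]
This is a polytope of dimension $9-K_Y^2$, and the negative of the intersection form makes it Euclidean. Let $\Xl$ be the union of all the $P_Y$ inside the Picard--Manin space, with the resulting length metric. We write $\Jl\subset\Bir_\k(\p^2)$ for the de Jonqui\`eres group, the stabiliser of a pencil of lines.

\begin{theorem}\label{thm:main}
Let $\k$ be algebraically closed. Then $\Xl$ is a complete $\CAT(0)$ polyhedral complex of dimension $8$. The group $\Bir_\k(\p^2)$ acts on it faithfully by cellular isometries, and fixes no point of $\Xl\cup\partial\Xl$. Moreover:
\begin{enumerate}
\item A subgroup fixes a point of $\Xl$ if and only if it has bounded degree or is conjugate to a subgroup of $\Jl$.
\item Every $g\in\Bir_\k(\p^2)$ is semisimple. It is elliptic if $\deg(g^n)=O(n)$ and hyperbolic otherwise. Its translation length $|g|$ satisfies
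\[\deg(g^n)\geq1+\tfrac92\,n^2|g|^2\quad\text{for all }n\geq1.\]
\end{enumerate}
\end{theorem}

Thus Halphen twists, which are parabolic on the hyperbolic space, have an axis in $\Xl$. Over an arbitrary field, the Cremona group acts on the complex of the algebraic closure. Finiteness of the dimension gives a Helly theorem for subgroups.

\begin{corollary}\label{cor:helly}
Let $\k$ be algebraically closed. Call a subgroup of $\Bir_\k(\p^2)$ \emph{elliptic} if it has bounded degree or is conjugate to a subgroup of $\Jl$. If any nine of the subgroups $\Gamma_1,\dots,\Gamma_m$, $m\geq9$, generate an elliptic group, then so do all of them together.
\end{corollary}

The number $8$ is an invariant of the group, and not only of the construction. For any field $\k$, let $G_\k\subset\Bir_\k(\p^2)$ be the group generated by $\Aut_\k(\p^2)$ and $\sigma$. The dimension of a $\CAT(0)$ space is understood in the sense of Kleiner \cite{Kle}, as the supremum of the topological dimensions of its compact subsets.

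\begin{theorem}\label{thm:seven}
Let $\k$ be a field with at least $256$ elements. Suppose that $G_\k$ acts by isometries on a complete $\CAT(0)$ space $Z$ of dimension at most $7$, and that $\Aut_\k(\p^2)$ has a bounded orbit. Then $G_\k$ fixes a point of $Z$. In particular, this holds for $\Bir_\k(\p^2)$ if $\k$ is algebraically closed.
\end{theorem}

Some hypothesis is needed: $\Bir_\C(\p^2)$ is the union of a strictly increasing sequence of subgroups, so it acts on a tree fixing an end and no point. We do not know whether, over $\C$, the hypothesis can be dropped if a fixed point at infinity is allowed. Over $\overline\F_p$ it can.

\begin{corollary}\label{cor:finite}
\leavevmode
\begin{enumerate}
\item For $q\geq256$, the finitely generated group $G_{\F_q}$ fixes a point in every isometric action on a complete $\CAT(0)$ space of dimension at most $7$, and acts without fixed point on one of dimension $8$.
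\item Every isometric action of $\Bir_{\overline\F_p}(\p^2)$ on a complete $\CAT(0)$ space $Z$ of dimension at most $7$ fixes a point of $Z\cup\partial Z$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main} is Lorentzian. On a rational surface of any Picard rank, the nef classes of anticanonical degree $1$ form a convex set in a Minkowski space. We show that its points with a spacelike supporting hyperplane come from surfaces with $K^2\geq1$, and then use that convex spacelike hypersurfaces are non-positively curved. This last principle is classical. Charney, Davis and Moussong \cite{CDM} applied it to the convex hulls of Epstein and Penner \cite{EP}. The hypersurfaces we use are level sets of the cosmological time studied by Bonsante \cite{Bon}, and Belraouti \cite{Bel} obtained $\CAT(0)$ spaces as their limits. We prove what we need of this theory directly.

The proof of Theorem~\ref{thm:seven} is a non-linear relative of the angle criteria for property (T) in \cite{DJ,Kas}. The dimension enters through the Jung inequality of Caprace and Lytchak \cite{CLy}.

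\section{A polyhedral complex associated to the Cremona group}\label{sec:complex}

In Sections~\ref{sec:complex} and~\ref{sec:curvature} the field $\k$ is algebraically closed, of any characteristic.

\subsection{Nef classes of anticanonical degree one}

A \emph{model} is a smooth projective surface $S$ with a birational map to $\p^2$, taken up to isomorphism over $\p^2$. We write $N(S)=N^1(S)_\R$. A model $S$ \emph{dominates} a model $Y$ if the induced map $S\dashrightarrow Y$ is a morphism, and we then view $N(Y)$ as a subspace of $N(S)$ by pull-back. Any finite set of models is dominated by a single one. The union of the $N(S)$ is
\[\Zl=\R\ell\oplus\bigoplus_p\R e_p,\]
where $\ell$ is the class of a line and $p$ runs over the proper and infinitely near points of $\p^2$. The intersection form, and the notions of integral, nef and effective class, make sense on $\Zl$. So does the \emph{anticanonical degree}
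\[\delta(x)=-K_S\cdot x\qquad(x\in N(S)),\]
by the projection formula. The group $\Bir_\k(\p^2)$ permutes the models and acts on $\Zl$ preserving all this structure, with $\deg g=\ell\cdot g\ell$. We put
\[Q(w)=-w^2,\qquad P_S=\{x\in N(S)\mid x\text{ is nef and }\delta(x)=1\}.\]

\begin{lemma}\label{lem:support}
Let $x\in\Zl$ be nef and let $Y$ be a model. Then $-K_Y\cdot x\geq\delta(x)$, with equality if and only if $x\in N(Y)$.
\end{lemma}
\begin{proof}
Take $S$ dominating $Y$ with $x\in N(S)$. Then $K_S=K_Y+E$, where $E$ is effective and its support is the exceptional locus of $S\to Y$. So $-K_Y\cdot x=\delta(x)+E\cdot x$, and $E\cdot x\geq0$ vanishes exactly when $x$ is orthogonal to all exceptional curves.
\end{proof}

A \emph{conic class} is the class $f$ of a fibre of a ruling on a model isomorphic to a Hirzebruch surface $\F_n$. It satisfies $f^2=0$ and $\delta(f)=2$. We call $f/2$ a \emph{conic point}, and write $\Vl$ for the set of conic points. After elementary transformations we can always take $n=1$. Hence $\Bir_\k(\p^2)$ is transitive on $\Vl$, and the stabilisers are the conjugates of $\Jl$. By the Hodge index theorem, distinct conic classes satisfy $f\cdot f'\geq1$.

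We use the cone theorem for a rational surface $Y$ in the following form \cite[Theorems 1.24 and 1.28]{KM}. A $K_Y$-negative extremal ray of $\NE(Y)$ is spanned by a $(-1)$-curve, by a fibre of a ruling of $Y\simeq\F_n$, or by a line in $Y\simeq\p^2$. For an ample $\mathbb Q$-divisor $A$, only finitely many extremal rays are $(K_Y+A)$-negative.

\begin{lemma}\label{lem:isotropic}
If $x\in P_S$ and $x^2=0$, then $x$ is a conic point.
\end{lemma}
\begin{proof}
Contracting $(-1)$-curves orthogonal to $x$, we may assume that there are none. The face $\NE(S)\cap x^\perp$ contains $x$, and $K_S\cdot x<0$. So this face contains a $K_S$-negative extremal ray, which can only be spanned by a conic class $f$. The Hodge index theorem gives $x=f/2$.
\end{proof}

\subsection{The complex}

\begin{definition}
A model $Y$ is \emph{small} if $K_Y^2\geq1$. Its \emph{level} is the least $n$ such that $Y$ dominates a model isomorphic to $\F_n$; models isomorphic to $\p^2$ have level $0$. We put
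\[\Xl=\bigcup_{Y\text{ small}}P_Y\subset\Zl,\]
and for $N\geq1$ we let $\Xl_N$ be the union of the $P_Y$ with $Y$ small of level at most $N$.
\end{definition}

Let $Y$ be small. By the Hodge index theorem, $Q$ is positive definite on $K_Y^\perp\subset N(Y)$. By Riemann--Roch, $-K_Y$ is effective and big. Every $x\in P_Y$ can be written as $x=-K_Y/K_Y^2+w$ with $w\in K_Y^\perp$, and $x^2\geq0$ gives $Q(w)\leq1$. So $P_Y$ is a compact convex set of dimension $9-K_Y^2$ in a Euclidean affine space.

If $Y$ dominates $\F_n$, we use the basis $s,f,e_1,\dots,e_r$ of $N(Y)$. Here $s$ is the section of $\F_n$ with $s^2=-n$, $f$ is the fibre, the $e_i$ are the total transforms of the exceptional curves, and $r\leq7$. The classes $s$, $e_i$ and $f-e_i$ are effective, and
\[-K_Y=2s+(n+2)f-\textstyle\sum_i e_i.\]

\begin{lemma}\label{lem:shapes}
For $Y$ small, $P_Y$ is a rational polytope. For fixed $N$, the small models of level at most $N$ give only finitely many isomorphism classes of triples formed by the Picard lattice, $K_Y$ and $P_Y$.
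\end{lemma}
\begin{proof}
Write $-K_Y=2A+E$ with $A$ ample and $E$ effective. An extremal ray of $\NE(Y)$ that is not $(K_Y+A)$-negative is $E$-negative, so it is spanned by a component of $E$. Hence $\NE(Y)$ is spanned by finitely many curves, and $P_Y$ is a rational polytope.

Suppose that $Y$ dominates $\F_n$ with $n\leq N$, and let $C$ be a curve spanning an extremal ray. It suffices to bound the coordinates of $C$ in the above basis. If $K_Y\cdot C\leq0$, then $C$ is a fibre of a ruling of $Y=\F_n$, or $(K_Y\cdot C,C^2)$ is $(-1,-1)$ or $(0,-2)$. There are finitely many such classes, as $Q$ is definite on $K_Y^\perp$.

If $K_Y\cdot C>0$, then $C$ is a component of an anticanonical divisor. Either $C$ is contracted by $Y\to\F_n$, and its coordinates lie in $\{-1,0,1\}$, or its image has degree at most $n+4$ for the very ample class $s+(n+1)f$. In the second case the class of the image and its multiplicities are bounded in terms of $n$.
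\end{proof}

By Lemma~\ref{lem:support}, $P_Y\cap P_{Y'}$ is the set where the function $x\mapsto-K_{Y'}\cdot x$ on $P_Y$ attains its lower bound $1$. It is therefore empty or a common face of $P_Y$ and $P_{Y'}$. So the faces of the $P_Y$ make $\Xl$ a Euclidean polyhedral complex of dimension $8$, on which $\Bir_\k(\p^2)$ acts. Each $\Xl_N$ is an invariant subcomplex with finitely many shapes of cells.

\begin{example}
The polytope of $\p^2$ is the point $o=\ell/3$. The polytope of the blow-up of $p\in\p^2$ is the segment from $o$ to the conic point $(\ell-e_p)/2$. Blowing up two points of $\p^2$ gives a triangle with angle $\arccos(-1/8)$ at $o$. The midpoint of the opposite side is fixed by the automorphism group of a model $\p^1\times\p^1$, and the two halves of the triangle correspond to triangles of Wright's complex.

If $Y$ is a del Pezzo surface of degree $1$, then $K_Y^\perp$ contains the lattice $E_8$, and the $(-1)$-curves are the classes $-K_Y+\alpha$ with $\alpha$ a root. So $P_Y$ is the Voronoi cell of $E_8$. In general, a del Pezzo surface of Picard rank $r$, that is, a rank $r$ fibration over a point in the sense of \cite{LZ}, gives a cell of dimension $r-1$.
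\end{example}

The complex $\Xl$ has infinitely many shapes of cells, but those of high level stay close to a conic point.

\begin{lemma}\label{lem:thin}
Suppose that the small model $Y$ dominates $\F_n$ with $n\geq9$, and let $f$ be the class of the fibre. For every $x\in P_Y$, the class $x-f/2$ is effective and $Q(x-f/2)\leq1/(n-5)$.
\end{lemma}
\begin{proof}
Write $x=as+bf-\sum m_ie_i$. As $x$ is nef, $0\leq m_i\leq a=x\cdot f$. The equation $\delta(x)=1$ reads $2b=1+a(n-2)+\sum m_i$, so
\[x-\tfrac12f=as+\sum m_i(f-e_i)+\tfrac12\Big(a(n-2)-\sum m_i\Big)f\]
is effective. Intersecting $x$ with $-K_Y=2s+(n+2-r)f+\sum(f-e_i)$ gives $(n-5)a\leq1$. Finally, $Q(x-f/2)=a-x^2\leq a$.
\end{proof}

\subsection{The metric}

A \emph{path} in $\Xl$ is a concatenation of finitely many segments, each lying in some $P_Y$ with $Y$ small. Its length is measured with $Q$. Let $d$ be the infimum of the lengths of paths in $\Xl$, and let $d_N$ be defined in the same way using only models of level at most $N$. Thus $d\leq d_N$ on $\Xl_N$.

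Every $P_Y$ meets one of the segments $P_{Y'}$ with $Y'\simeq\F_1$. The union of these segments is connected, because $\Bir_\k(\p^2)$ is generated by $\Aut_\k(\p^2)$ and $\Jl$. So $\Xl$ and the $\Xl_N$ are connected. By Bridson's theorem on complexes with finitely many shapes \cite[Theorem I.7.50]{BH}, $(\Xl_N,d_N)$ is a complete geodesic metric space.

\begin{lemma}\label{lem:conic}
There is a constant $0<c\leq1/2$ such that the following hold, with $\eps=c/8$. Let $v=f/2$ be a conic point and let $Y$ be small.
\begin{enumerate}
\item\label{conic:1} If $v\notin P_Y$, then $x\cdot f\geq c$ for all $x\in P_Y$.
\item\label{conic:2} If $x\in P_Y$ and $d(v,x)<4\eps$, then $v\in P_Y$ and $d(v,x)^2=Q(x-v)$. Distinct conic points are at distance at least $4\eps$.
\item\label{conic:3} For every $\eta>0$ there is $N$ such that, if $P_Y$ contains a point at distance at least $\eta$ from $\Vl$, then $Y$ has level at most $N$.
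\end{enumerate}
\end{lemma}
\begin{proof}
(\ref{conic:1}) If $Y$ has level at least $9$, let $f'\neq f$ be the fibre class of Lemma~\ref{lem:thin}. Then $x\cdot f\geq f'\cdot f/2\geq1/2$. By Lemma~\ref{lem:shapes}, there is an integer $M\geq2$ such that $Mz$ is integral for every vertex $z$ of $\Xl_8$. If $z\neq v$, then $z\cdot f>0$ by the Hodge index theorem, so $z\cdot f\geq1/M$. We take $c=1/M$.

(\ref{conic:2}) If $v\in P_Y$, the orthogonal projection $w$ of $f$ to $K_Y^\perp$ satisfies $Q(w)=4/K_Y^2\leq4$. So $x\mapsto x\cdot f$ is $2$-Lipschitz on $P_Y$. Together with (\ref{conic:1}), this shows that $x\mapsto\min(x\cdot f,c)$ is $2$-Lipschitz on $\Xl$. Hence a path from $v$ of length less than $c/2=4\eps$ only meets polytopes $P_Y$ that contain $v$, and it meets no other conic point. On each of these polytopes the function $x\mapsto\sqrt{Q(x-v)}$ is $1$-Lipschitz, so the segments issuing from $v$ are shortest paths.

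(\ref{conic:3}) This follows from Lemma~\ref{lem:thin}.
\end{proof}

\begin{proposition}\label{prop:complete}
The space $(\Xl,d)$ is a complete length space, and its compact subsets have topological dimension at most $8$.
\end{proposition}
\begin{proof}
Let $x$ be at distance at least $2\eta>0$ from $\Vl$, and let $N$ be given by Lemma~\ref{lem:conic}(\ref{conic:3}). Almost shortest paths between points of the ball $B(x,\eta/3)$ stay at distance at least $\eta$ from $\Vl$, so $d=d_N$ on this ball. By Lemma~\ref{lem:conic}(\ref{conic:2}), a point at distance $0$ from $\Vl$ is a conic point. Hence $d$ is a metric.

Along a Cauchy sequence, the distance to $\Vl$ converges. If the limit is $0$, the sequence converges to a conic point, because $\Vl$ is uniformly discrete. Otherwise the sequence eventually lies in one of the above balls, and converges in $\Xl_N$.

A compact subset of $\Xl$ is the union of a finite subset of $\Vl$ and of countably many compact sets, each isometric to a subset of some $(\Xl_N,d_N)$. These have dimension at most $8$, and we conclude by the countable sum theorem.
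\end{proof}

The interior of an $8$-dimensional cell is locally isometrically embedded, so the value $8$ is attained.

\section{The curvature of $\Xl$}\label{sec:curvature}

\subsection{Spacelike supporting hyperplanes}

Fix a model $S\not\simeq\p^2$, of arbitrary Picard rank. The space $V=N(S)$ is a Minkowski space. We call \emph{future cone} the component of $\{w^2>0\}$ containing the ample classes, and write $\Hy$ for the hyperboloid $\{\nu^2=1\}$ inside it. The set $P_S$ is non-empty, closed and convex, and lies in the closure of the future cone. For $\nu\in\Hy$, let
\[F(\nu)=\{x\in P_S\mid \nu\cdot x\leq\nu\cdot z\text{ for all }z\in P_S\}.\]
For fixed $x$, the set of $\nu\in\Hy$ with $x\in F(\nu)$ is geodesically convex, since it is cut out by linear inequalities.

\begin{proposition}\label{prop:faces}
For every $\nu\in\Hy$ we have $F(\nu)\subset\Xl$. If $S$ dominates a small model $Y$, then $P_Y=F(\nu_Y)$, where $\nu_Y=-K_Y/\sqrt{K_Y^2}\in\Hy$.
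\end{proposition}
\begin{proof}
The second claim is Lemma~\ref{lem:support}. For the first, let $x\in F(\nu)$. By Lemma~\ref{lem:isotropic} we may assume that $x^2>0$. Contracting $(-1)$-curves orthogonal to $x$, we reach a model $Y$ dominated by $S$ such that $x\in P_Y$ and no $(-1)$-curve on $Y$ is orthogonal to $x$. A curve $C\subset Y$ with $x\cdot C=0$ has $C^2<0$, so $K_Y\cdot C\geq0$ by adjunction.

Suppose that $e:=K_Y^2\leq0$, and put $w=K_Y+ex$. Then
\[\delta(w)=0,\qquad w^2=-e+e^2x^2\geq0,\qquad w\cdot x=-1+ex^2<0.\]
So $-w$ is a non-zero vector in the closed future cone, and $\nu\cdot w<0$.

We claim that $x+\lambda w$ is nef for small $\lambda>0$. Write $x=A+E$ on $Y$, with $A$ ample and $E$ effective. For small $\lambda$ the class $A+\lambda w$ is ample, so only the finitely many components $C$ of $E$ need to be checked. If $x\cdot C>0$, then $(x+\lambda w)\cdot C>0$ for small $\lambda$. If $x\cdot C=0$, then $w\cdot C=K_Y\cdot C\geq0$.

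Hence $x+\lambda w\in P_S$ and $\nu\cdot(x+\lambda w)<\nu\cdot x$, a contradiction. So $Y$ is small.
\end{proof}

\begin{lemma}\label{lem:local}
Every $x\in\Xl\cap V$ has a neighbourhood $U$ in the vector space $V$ such that, for each $x'\in\Xl\cap U$, some $P_Y$ with $Y$ small contains both $x$ and $x'$.
\end{lemma}
\begin{proof}
If $x=f/2$ is a conic point, take $U=\{x'\mid x'\cdot f<c\}$ and apply Lemma~\ref{lem:conic}(\ref{conic:1}). Otherwise $x^2>0$, and we start with a compact neighbourhood $U$ of $x$ in the future cone.

For $Y$ small, let $k_Y\in V$ be the push-forward of $-K_Y$ from a model dominating $S$ and $Y$. This is the orthogonal projection of $-K_Y$ to $V$. It is an integral class with $k_Y^2\geq K_Y^2>0$, and by Lemma~\ref{lem:support},
\[P_Y\cap V=\{z\in P_S\mid k_Y\cdot z=1\}.\]
If this set meets $U$, then $k_Y$ lies in the future cone and has product $1$ with a point of $U$. This confines $k_Y$ to a bounded set. So only finitely many distinct sets $P_Y\cap V$ meet $U$. They are closed, and we shrink $U$ to avoid those that do not contain $x$.
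\end{proof}

\subsection{Convex spacelike hypersurfaces}

For $t>0$, let
\[\Sigma_t=\{x+t\nu\mid\nu\in\Hy,\ x\in F(\nu)\}\subset V.\]
We choose coordinates $y=(y_0,\bar y)\in\R\times\R^m$ on $V$ in which $y^2=y_0^2-|\bar y|^2$ and $y_0>0$ on the future cone.

\begin{lemma}\label{lem:graph}
The set $\Sigma_t$ is the graph of a convex $C^1$ function $u\colon\R^m\to\R$ with $|\nabla u|<1$. Each $y\in\Sigma_t$ has a unique expression $y=r(y)+t\nu(y)$ with $\nu(y)\in\Hy$ and $r(y)\in F(\nu(y))$, and the maps $r,\nu\colon\Sigma_t\to V$ are continuous.
\end{lemma}
\begin{proof}
Define
\[u(\xi)=\min_{x\in P_S}\Big(x_0+\sqrt{t^2+|\xi-\bar x|^2}\Big).\]
The minimum is attained because $x_0\geq|\bar x|$ on $P_S$. The expression in brackets is convex in $(x,\xi)$, so $u$ is convex.

Given $\xi$ and $x\in P_S$, let $\nu\in\Hy$ be defined by $t\bar\nu=\xi-\bar x$. The expression in brackets equals $x_0+t\nu_0$, and its derivative at $x$ in the direction $z-x$ is $\nu\cdot(z-x)/\nu_0$. So $x$ is a minimiser if and only if $x\in F(\nu)$. This shows that $\Sigma_t$ is the graph of $u$.

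For a minimiser $x$, the smooth function $\xi'\mapsto x_0+\sqrt{t^2+|\xi'-\bar x|^2}$ touches the convex function $u$ from above at $\xi$. Hence $u$ is differentiable at $\xi$, with $\nabla u(\xi)=\bar\nu/\nu_0$. A differentiable convex function is $C^1$, and $\nabla u(\xi)$ determines $\nu$ continuously.
\end{proof}

Thus $Q$ induces on $\Sigma_t$ the continuous Riemannian metric $|d\xi|^2-du^2$. Let $d_{\Sigma_t}$ be the associated length metric.

\begin{lemma}\label{lem:sigma}
\leavevmode
\begin{enumerate}
\item\label{sigma:1} The map $r\colon(\Sigma_t,d_{\Sigma_t})\to(\Xl,d)$ is $1$-Lipschitz.
\item\label{sigma:2} For $y,y'\in\Sigma_t$ we have $d_{\Sigma_t}(y,y')^2\leq Q(y-y')$.
\item\label{sigma:3} The six distances between four given points of $\Sigma_t$ can be approximated arbitrarily well by the distances between four points of a $\CAT(0)$ space.
\end{enumerate}
\end{lemma}
\begin{proof}
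(\ref{sigma:1}) The map $r$ takes values in $\Xl$ by Proposition~\ref{prop:faces}. For $y=x+t\nu$ and $y'=x'+t\nu'$ in $\Sigma_t$, we have
\[Q(y-y')=Q(x-x')+t^2Q(\nu-\nu')+2t\big(\nu\cdot(x'-x)+\nu'\cdot(x-x')\big).\]
The last term is non-negative by the definition of $F$. We have $Q(\nu-\nu')=2\cosh d_\Hy(\nu,\nu')-2\geq d_\Hy(\nu,\nu')^2$. If $y$ is fixed and $y'$ is close to $y$, then $x$ and $x'$ lie in a common polytope by Lemma~\ref{lem:local}, so $Q(x-x')\geq d(x,x')^2$. For such $y'$ we obtain
\begin{equation}\label{eq:monotone}
d(x,x')^2+t^2d_\Hy(\nu,\nu')^2\leq Q(y-y').
\end{equation}
Along a $C^1$ curve $\gamma$ in $\Sigma_t$, the upper metric derivative of $r\circ\gamma$ is therefore at most $\sqrt{Q(\dot\gamma)}$ at every point. Integrating proves the claim.

(\ref{sigma:2}) Put $\xi=\bar y$, $\xi'=\bar y'$ and $\phi(\lambda)=u((1-\lambda)\xi+\lambda\xi')$. By Jensen's inequality, the curve in $\Sigma_t$ above the segment $[\xi,\xi']$ has length
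\[\int_0^1\sqrt{|\xi-\xi'|^2-\dot\phi(\lambda)^2}\,d\lambda\leq\sqrt{|\xi-\xi'|^2-(\phi(1)-\phi(0))^2}=\sqrt{Q(y-y')}.\]

(\ref{sigma:3}) We identify $\Sigma_t$ with $\R^m$. Inequality \eqref{eq:monotone} also shows that $\nu\colon\Sigma_t\to\Hy$ is $1/t$-Lipschitz. So on every $d_{\Sigma_t}$-ball, $|\nabla u|$ is bounded away from $1$ and the metric is comparable to the Euclidean one. Hence closed balls are compact.

Let the four points lie in a ball of radius $R$, and let $B$ be the concentric closed ball of radius $10R$. Let $\tilde u$ be the supremum of the affine functions tangent to $u$ at the points of a compact neighbourhood of $B$. Then $\tilde u$ is convex, has Lipschitz constant less than $1$, and equals $u$ near $B$. By convolution we obtain smooth convex functions $u_j$ on $\R^m$, with the same Lipschitz bound, that converge to $u$ in the $C^1$ sense on $B$.

The metric $g_j=|d\xi|^2-du_j^2$ is complete. It is induced on a spacelike hypersurface of $V$ whose second fundamental form $\mathrm{II}$ is a positive multiple of the Hessian of $u_j$, and so is positive semi-definite. By the Gauss equation in Minkowski space, the sectional curvature of the plane spanned by orthonormal vectors $w,w'$ is
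\[-\big(\mathrm{II}(w,w)\,\mathrm{II}(w',w')-\mathrm{II}(w,w')^2\big)\leq0.\]
So $(\R^m,g_j)$ is $\CAT(0)$, by the Cartan--Hadamard theorem. On $B$, the metrics $g_j$ converge uniformly to the metric of $\Sigma_t$. For large $j$, almost shortest curves between the four points do not leave $B$. So the six distances converge.
\end{proof}

\begin{proposition}\label{prop:cat0}
The space $\Xl$ is $\CAT(0)$, and $d(x,x')^2\leq Q(x-x')$ for all $x,x'\in\Xl$.
\end{proposition}
\begin{proof}
Let $x_1,\dots,x_4\in\Xl$ and $\eta>0$. Join each pair $x_i,x_j$ by a path of length less than $d(x_i,x_j)+\eta$. These paths use finitely many polytopes $P_Y$, and we choose $S$ dominating all the models $Y$ involved. For each $i$, pick one of these models $Y_i$ with $x_i\in P_{Y_i}$, and put $y_i=x_i+t\nu_{Y_i}\in\Sigma_t$.

We lift the paths to $\Sigma_t$, using Proposition~\ref{prop:faces}. A segment in $P_Y$ is translated by $t\nu_Y$, which does not change its length. At a point $z\in P_Y\cap P_{Y'}$ where the polytope changes, and likewise at the two ends, we insert the arc $z+t\nu$, with $\nu$ running along the geodesic of $\Hy$ from $\nu_Y$ to $\nu_{Y'}$. This arc lies in $\Sigma_t$ and has length $t\,d_\Hy(\nu_Y,\nu_{Y'})$. With Lemma~\ref{lem:sigma}(\ref{sigma:1}) we obtain, for $t$ small,
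\[d(x_i,x_j)\leq d_{\Sigma_t}(y_i,y_j)\leq d(x_i,x_j)+2\eta.\]

By Lemma~\ref{lem:sigma}(\ref{sigma:3}), the distances between the $x_i$ are thus limits of distances between quadruples in $\CAT(0)$ spaces. A complete length space with this property is $\CAT(0)$ \cite[Theorem II.3.9]{BH}, and Proposition~\ref{prop:complete} applies.

Finally, Lemma~\ref{lem:sigma}(\ref{sigma:2}) gives $d(x_1,x_2)^2\leq Q(y_1-y_2)$, and we let $t$ tend to $0$.
\end{proof}

\subsection{Semisimplicity}

Recall that an isometry $g$ is \emph{semisimple} if the infimum $|g|=\inf_xd(x,gx)$ is attained. It is then \emph{elliptic} if $|g|=0$ and \emph{hyperbolic} otherwise. Bridson proved that every cellular isometry of a connected polyhedral complex with finitely many shapes is semisimple \cite{Bri}. We reduce to this case.

\begin{proposition}\label{prop:semisimple}
Every $g\in\Bir_\k(\p^2)$ is semisimple on $\Xl$.
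\end{proposition}
\begin{proof}
We may assume that $g$ fixes no conic point. For $v\in\Vl$, let $B_v$ be the closed ball of radius $\eps$ about $v$. By Lemma~\ref{lem:conic}, these balls are at distance at least $2\eps$ from each other.

Choose paths $\gamma_i$ from a point $x_i$ to $gx_i$ whose lengths tend to $|g|$. We can arrange that $d(x_i,\Vl)\geq\eps$. Indeed, if $x_i\in B_v$, then $gx_i\in B_{gv}$ with $gv\neq v$, so $\gamma_i$ has a point at distance $\eps$ from $v$. We start the path at this point, and append the image under $g$ of the part that was cut off.

The path $\gamma_i$ meets a bounded number of balls $B_v$. Its length exceeds $d(x_i,gx_i)$ by an amount tending to $0$, so for large $i$ it does not return to a ball after visiting another one. Passing to a subsequence, we may assume that the number of balls met is constant, and that the distance from $\gamma_i$ to the centre of the $l$-th ball tends to a limit $\eta_l$.

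For each $l$ with $\eta_l=0$, we replace the part of $\gamma_i$ between its first and last points in the $l$-th ball by the two radii through these points. The new radii have total length $2\eps$, and the old part had length at least $2\eps-o(1)$. So the lengths still tend to $|g|$.

There is now $\eta>0$ such that, for large $i$, every segment of $\gamma_i$ lies in a polytope containing a point at distance at least $\eta$ from $\Vl$. For the radii this uses Lemma~\ref{lem:conic}(\ref{conic:2}). By Lemma~\ref{lem:conic}(\ref{conic:3}), all these paths lie in a single $\Xl_N$. Bridson's theorem gives $x\in\Xl_N$ with $d_N(x,gx)\leq|g|$, and then $d(x,gx)=|g|$.
\end{proof}

\section{Actions in dimension at most seven}\label{sec:seven}

In this section $\k$ is a field with at least $256$ elements, and $G_\k$ acts by isometries on a complete $\CAT(0)$ space $Z$ of dimension at most $7$. We write $Z^K$ for the closed convex set of fixed points of a subgroup $K$.

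We use the following standard properties of complete $\CAT(0)$ spaces, see \cite[Chapters II.1 and II.2]{BH} and \cite[\S3.1]{CLy}. In a quadrilateral, the sum of the squares of the diagonals is at most the sum of the squares of the sides. A nested family of non-empty bounded closed convex sets has a common point, so a continuous convex function with bounded sublevel sets has a minimum. If $b$ is the projection of $a$ to a closed convex set containing $z$, then $d(a,z)^2\geq d(a,b)^2+d(b,z)^2$. A non-empty bounded set $T$ has a circumradius $r(T)$ and a unique circumcentre $c(T)$, and
\begin{equation}\label{eq:centre}
\sup_{w\in T}d(z,w)^2\geq r(T)^2+d(z,c(T))^2\qquad\text{for all }z\in Z.
\end{equation}

The dimension is used through two results of Caprace and Lytchak \cite[Lemma 3.1 and Theorem 1.3]{CLy}. In dimension at most $n$, the circumradius of $T$ is the supremum of the circumradii of its subsets with at most $n+1$ points, and $r(T)^2\leq\frac n{2(n+1)}\operatorname{diam}(T)^2$. For $n=7$ this reads
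\begin{equation}\label{eq:jung}
r(T)^2\leq\tfrac7{16}\operatorname{diam}(T)^2.
\end{equation}

\subsection{Two subgroups and a square}

We use affine coordinates $(x,y)=[x:y:1]$. Let $A=\Aut_\k(\p^2)$, let $A_p\subset A$ be the stabiliser of $p=[0:1:0]$, and let $B=\PGL_2(\k)\times\PGL_2(\k)$ act on the two coordinates separately. The group $H$ of maps $(x,y)\mapsto(ax+b,cy+d)$ is contained in both $A_p$ and $B$. We also need the involutions
\[\sigma=(1/x,1/y)\in B,\qquad\theta=(1/x,y/x)\in A_p,\qquad\tau=(y,x)\in A.\]
The map $\tau$ normalises $B$, and $\sigma\theta=\theta\sigma=(x,x/y)$. Every element of $B$ is a product of two elements of $H\sigma H$, so $B\subset G_\k$.

We have $B/H=\p^1(\k)\times\p^1(\k)$ and $A_p/H=\p^2(\k)\setminus\{p\}$. Two points of $B/H$ are \emph{in general position} if both their coordinates differ. Two points of $A_p/H$ are \emph{in general position} if they are distinct and not collinear with $p$. In each case the group is transitive on pairs in general position. The pairs $(H,\sigma H)$ and $(H,\theta H)$ are of this kind.

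\begin{lemma}\label{lem:average}
Let $(K,\iota)$ be $(B,\sigma)$ or $(A_p,\theta)$, and let $z\in Z^H$. Then $Z^K\neq\emptyset$ and
\[d(z,Z^K)^2\leq\tfrac7{16}\,d(z,\iota z)^2.\]
\end{lemma}
\begin{proof}
We map $K/H$ to $Z$ by $gH\mapsto gz$. Call a non-empty finite set $T\subset K/H$ \emph{general} if its points are pairwise in general position. Write $r(T)$ and $c(T)$ for the circumradius and circumcentre of its image. That image has diameter at most $d(z,\iota z)$. By \eqref{eq:jung}, the supremum $r$ of $r(T)$ over general sets satisfies $r^2\leq\frac7{16}d(z,\iota z)^2$.

Let $\eta>0$. Choose a general set $T$ with at most $8$ points and $r(T)^2\geq r^2-\eta^2$. By \eqref{eq:centre}, any general set $T'$ containing a translate $hT$ satisfies $d(c(T'),c(hT))\leq\eta$.

Let $g\in K$. There is $h\in K$ such that every point of $hT$ is in general position with every point of $T\cup gT$. For infinite $\k$, these are finitely many non-empty open conditions, and $K$ is Zariski dense in a connected algebraic group. For $\k=\F_q$, there are at most $128$ conditions. Each fails for a proportion at most $2/(q+1)$ of the elements $h$, and $256<q+1$.

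The sets $T\cup hT$ and $gT\cup hT$ are general. So $c(T)$ and $c(gT)=gc(T)$ are both within $2\eta$ of $c(hT)$. Hence the $K$-orbit of $c(T)$ has diameter at most $4\eta$. Its circumcentre is fixed by $K$ and lies within $4\eta$ of $c(T)$. This fixed point is at distance at most $r+4\eta$ from a point of the orbit $Kz$, and so from $z$.
\end{proof}

For $\alpha\in Z^{A_p}$ and $\beta\in Z^B$, put
\[m(\alpha,\beta)=\inf\{d(\alpha,j)+d(\beta,j)\mid j\in Z^{A_p}\cap Z^B\}.\]

\begin{lemma}\label{lem:square}
For $\alpha\in Z^{A_p}$ and $\beta\in Z^B$ we have $m(\alpha,\beta)\leq\sqrt8\,d(\alpha,\beta)$. In particular, $Z^{A_p}\cap Z^B$ is not empty.
\end{lemma}
\begin{proof}
Fix $0<\mu<1/\sqrt8$. Let $(\alpha',\beta')\in Z^{A_p}\times Z^B$ minimise the convex function
\[\Phi(\alpha',\beta')=d(\alpha',\beta')+\mu\big(d(\alpha,\alpha')+d(\beta,\beta')\big),\]
and suppose that $s=d(\alpha',\beta')>0$.

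All four sides of the quadrilateral $\alpha',\beta',\sigma\alpha',\theta\beta'$ have length $s$. For three of them this is clear from $\sigma\beta'=\beta'$ and $\theta\alpha'=\alpha'$. For the remaining one,
\[d(\sigma\alpha',\theta\beta')=d(\alpha',\sigma\theta\beta')=d(\alpha',\theta\sigma\beta')=d(\theta\alpha',\sigma\beta')=s.\]
So one of $d(\alpha',\sigma\alpha')^2$ and $d(\beta',\theta\beta')^2$ is at most $2s^2$. We treat the first case; the second is the same with the roles of $B$ and $A_p$ exchanged.

By Lemma~\ref{lem:average} there is $\beta''\in Z^B$ with $d(\alpha',\beta'')^2\leq\frac78s^2$. In the Euclidean comparison triangle of $\alpha',\beta',\beta''$, the angle $\chi$ at $\beta'$ is acute and satisfies $\sin^2\chi\leq7/8$. So $\cos\chi\geq1/\sqrt8$. Moving $\beta'$ by a small distance $\lambda$ towards $\beta''$ decreases $d(\alpha',\beta')$ by at least $\lambda/\sqrt8-O(\lambda^2)$, and increases the other term of $\Phi$ by at most $\mu\lambda$. This contradicts minimality.

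Hence $\alpha'=\beta'\in Z^{A_p}\cap Z^B$, and $\mu\,m(\alpha,\beta)\leq\Phi(\alpha',\beta')\leq\Phi(\alpha,\beta)=d(\alpha,\beta)$. We let $\mu$ tend to $1/\sqrt8$.
\end{proof}

\subsection{A contraction}

\begin{proposition}\label{prop:contraction}
Let $a\in Z^A$ and $s=d(a,Z^B)$. There is $a'\in Z^A$ with
\[d(a',Z^B)^2\leq\tfrac{27}{28}\,s^2\qquad\text{and}\qquad d(a,a')\leq2\sqrt8\,s.\]
\end{proposition}
\begin{proof}
The set $Z^B$ is not empty by Lemma~\ref{lem:average}. Let $b$ be the projection of $a$ to $Z^B$. As $\tau$ fixes $a$ and preserves $Z^B$, it fixes $b$. Choose $j\in Z^{A_p}\cap Z^B$ realising $m(a,b)$, and put $L=d(a,j)$ and $R=d(b,j)$. Then
\begin{equation}\label{eq:LR}
L^2\geq s^2+R^2\qquad\text{and}\qquad L+R\leq\sqrt8\,s.
\end{equation}

We first show that $R^2\leq\frac97s^2$. We may assume that $R>0$. Let $\varphi$ be the angle at $j$ in the comparison triangle of $a,j,b$. Let $\alpha\in Z^{A_p}$ be the point of the geodesic $[j,a]$ at distance $R$ from $j$, so that $d(\alpha,b)\leq2R\sin(\varphi/2)$. By Lemma~\ref{lem:square},
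\[L+R=m(a,b)\leq d(a,\alpha)+m(\alpha,b)\leq L-R+2\sqrt8\,R\sin(\varphi/2).\]
So $\sin^2(\varphi/2)\geq1/8$, that is, $\cos\varphi\leq3/4$. The law of cosines gives
\[s^2\geq L^2+R^2-\tfrac32LR=\big(L-\tfrac34R\big)^2+\tfrac7{16}R^2.\]
Together with the first inequality of \eqref{eq:LR}, this forces $L\geq\frac43R$. Therefore $s^2\geq\big(\frac{49}{144}+\frac7{16}\big)R^2=\frac79R^2$.

Now consider the orbit $Aj$. The point $j$ is fixed by $A_p$, the group $A$ is $2$-transitive on $A/A_p=\p^2(\k)$, and $\tau p\neq p$. So the orbit has diameter $D=d(j,\tau j)$, and $D\leq2R$ because $\tau b=b$. Its circumcentre $a'$ is fixed by $A$. By \eqref{eq:jung}, the distances from $a'$ to $j$ and to $\tau j$ have square at most $\frac7{16}D^2$. The midpoint of $[j,\tau j]$ lies in $Z^B$, so
\[d(a',Z^B)^2\leq\tfrac7{16}D^2-\tfrac14D^2\leq\tfrac34R^2\leq\tfrac{27}{28}s^2.\]
Finally, $d(a,a')\leq L+D\leq2(L+R)\leq2\sqrt8\,s$.
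\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:complete} and~\ref{prop:cat0}, $\Xl$ is a complete $\CAT(0)$ complex of dimension $8$. An element acting trivially fixes $o=\ell/3$, so it is linear. It also fixes every point $(\ell-e_p)/2$ with $p\in\p^2$, so it is the identity.

The group $\Aut_\k(\p^2)$ permutes the classes $e_p$ with infinite orbits, so $o$ is its only fixed point in $\Xl$. It fixes no point of $\partial\Xl$, as it would fix pointwise the geodesic ray from $o$ to such a point. Since $\sigma o\neq o$, the Cremona group fixes no point of $\Xl\cup\partial\Xl$.

For any $g$, Proposition~\ref{prop:cat0} gives
\begin{equation}\label{eq:degree}
d(o,go)^2\leq Q(o-go)=\tfrac29(\deg g-1).
\end{equation}

(1) A subgroup of bounded degree has a bounded orbit by \eqref{eq:degree}, and so a fixed point. A conjugate of $\Jl$ fixes a conic point. Conversely, suppose that $\Gamma$ fixes $x\in\Xl$. If $x^2=0$, then $x$ is a conic point by Lemma~\ref{lem:isotropic}, and $\Gamma$ is conjugate to a subgroup of $\Jl$. If $x^2>0$, all the classes $g\ell$ with $g\in\Gamma$ are at the same hyperbolic distance from $x/\sqrt{x^2}$. So $\deg g=\ell\cdot g\ell$ is bounded on $\Gamma$.

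(2) Semisimplicity is Proposition~\ref{prop:semisimple}. We have $d(o,g^no)\geq|g^n|=n|g|$, so \eqref{eq:degree} gives the stated inequality. In particular, the degrees of a hyperbolic element grow at least quadratically. By (1), an elliptic element has iterates of bounded degree or is conjugate into $\Jl$, and in the latter case the degrees grow at most linearly \cite{DF}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:helly}]
For each set $I$ of nine indices, Theorem~\ref{thm:main}(1) gives a point $x_I\in\Xl$ fixed by all $\Gamma_i$ with $i\in I$. Let $C_i$ be the closed convex hull of the $x_I$ with $i\in I$. It is bounded and fixed pointwise by $\Gamma_i$, and any nine of the $C_i$ meet.

In a $\CAT(0)$ space of dimension at most $8$, a finite family of open convex sets has a common point if any nine of them do \cite[Proposition 5.3]{Kle}, \cite[Lemma 2.2]{CLy}. So for every $\eta>0$, the closed $\eta$-neighbourhoods of the $C_i$ have a non-empty intersection. These intersections are nested, bounded, closed and convex. They therefore have a common point, which lies in every $C_i$. We conclude by Theorem~\ref{thm:main}(1).
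\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seven}]
As $A=\Aut_\k(\p^2)$ has a bounded orbit, it fixes a point $a_0$. Iterating Proposition~\ref{prop:contraction}, we obtain points $a_n\in Z^A$ such that $d(a_n,Z^B)$ and $d(a_n,a_{n+1})$ tend to $0$ geometrically. The limit of the $a_n$ is fixed by $A$ and by $\sigma\in B$, hence by $G_\k$. If $\k$ is algebraically closed, then $G_\k=\Bir_\k(\p^2)$ by the Noether--Castelnuovo theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
(1) The group $\Aut_{\F_q}(\p^2)$ is finite, so Theorem~\ref{thm:seven} applies to every action in dimension at most $7$. The group $G_{\F_q}$ contains $\theta\circ(1/x,y)\circ\tau=(y,xy)$, whose degrees grow exponentially. By Theorem~\ref{thm:main}(2), it has no fixed point in the complex $\Xl$ of $\overline\F_q$.

(2) The Cremona group over $\overline\F_p$ is the union of an increasing sequence of groups $G_{\F_q}$ with $q\geq256$. By (1), their fixed sets form a nested sequence of non-empty closed convex subsets of $Z$. In a complete $\CAT(0)$ space of finite dimension, either such sets have a common point or their boundaries at infinity do \cite[Theorem 1.1]{CLy}. In both cases this point is fixed by the whole group.
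\end{proof}

\begin{remark}
Let $\k$ be a perfect field. Its absolute Galois group permutes the models over $\overline\k$ and acts on $\Xl$ by isometries fixing $o$. The fixed set is closed and convex, so it is a complete $\CAT(0)$ space on which $\Bir_\k(\p^2)$ acts. Over $\R$, the amalgam of \cite{Zim} gives in addition an action on a tree in which $\Aut_\R(\p^2)$ fixes a vertex. So Theorem~\ref{thm:seven} holds for $G_\R$, but fails for the full group $\Bir_\R(\p^2)$ already in dimension $1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bel}
M.~Belraouti.
\newblock Asymptotic behavior of Cauchy hypersurfaces in constant curvature space-times.
\newblock {\em Geom. Dedicata}, 190:103--133, 2017.

\bibitem{Bon}
F.~Bonsante.
\newblock Flat spacetimes with compact hyperbolic Cauchy surfaces.
\newblock {\em J. Differential Geom.}, 69(3):441--521, 2005.

\bibitem{Bri}
M.~R. Bridson.
\newblock On the semisimplicity of polyhedral isometries.
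\newblock {\em Proc. Amer. Math. Soc.}, 127(7):2143--2146, 1999.

\bibitem{BH}
M.~R. Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Grundlehren der mathematischen Wissenschaften 319. Springer, 1999.

\bibitem{Can}
S.~Cantat.
\newblock Sur les groupes de transformations birationnelles des surfaces.
\newblock {\em Ann. of Math. (2)}, 174(1):299--340, 2011.

\bibitem{CL}
S.~Cantat and S.~Lamy.
\newblock Normal subgroups in the Cremona group.
\newblock {\em Acta Math.}, 210(1):31--94, 2013. With an appendix by Y.~de Cornulier.

\bibitem{CLy}
P.-E. Caprace and A.~Lytchak.
\newblock At infinity of finite-dimensional CAT(0) spaces.
\newblock {\em Math. Ann.}, 346(1):1--21, 2010.

\bibitem{CDM}
R.~Charney, M.~Davis, and G.~Moussong.
\newblock Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds.
\newblock {\em Michigan Math. J.}, 44(1):201--208, 1997.

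\bibitem{DF}
J.~Diller and C.~Favre.
\newblock Dynamics of bimeromorphic maps of surfaces.
\newblock {\em Amer. J. Math.}, 123(6):1135--1169, 2001.

\bibitem{DJ}
J.~Dymara and T.~Januszkiewicz.
\newblock Cohomology of buildings and their automorphism groups.
\newblock {\em Invent. Math.}, 150(3):579--627, 2002.

\bibitem{EP}
D.~B.~A. Epstein and R.~C. Penner.
\newblock Euclidean decompositions of noncompact hyperbolic manifolds.
\newblock {\em J. Differential Geom.}, 27(1):67--80, 1988.

\bibitem{He}
Y.~He.
\newblock On syzygies of Mori fibre spaces.
\newblock Preprint, arXiv:2311.08609.

\bibitem{Kas}
M.~Kassabov.
\newblock Subspace arrangements and property T.
\newblock {\em Groups Geom. Dyn.}, 5(2):445--477, 2011.

\bibitem{Kle}
B.~Kleiner.
\newblock The local structure of length spaces with curvature bounded above.
\newblock {\em Math. Z.}, 231(3):409--456, 1999.

\bibitem{KM}
J.~Koll\'ar and S.~Mori.
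\newblock {\em Birational geometry of algebraic varieties}.
\newblock Cambridge Tracts in Mathematics 134. Cambridge University Press, 1998.

\bibitem{LZ}
S.~Lamy and S.~Zimmermann.
\newblock Signature morphisms from the Cremona group over a non-closed field.
\newblock {\em J. Eur. Math. Soc.}, 22(10):3133--3173, 2020.

\bibitem{Lon}
A.~Lonjou.
\newblock Sur l'hyperbolicit\'e de graphes associ\'es au groupe de Cremona.
\newblock {\em \'Epijournal G\'eom. Alg\'ebrique}, 3, Article 11, 2019.

\bibitem{LU}
A.~Lonjou and C.~Urech.
\newblock Actions of Cremona groups on CAT(0) cube complexes.
\newblock {\em Duke Math. J.}, 170(17):3703--3743, 2021.

\bibitem{Wri}
D.~Wright.
\newblock Two-dimensional Cremona groups acting on simplicial complexes.
\newblock {\em Trans. Amer. Math. Soc.}, 331(1):281--300, 1992.

\bibitem{Zim}
S.~Zimmermann.
\newblock The real plane Cremona group is an amalgamated product.
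\newblock {\em Ann. Inst. Fourier}, 71, 2021.

\end{thebibliography}

\end{document}
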